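# Stahl's theorem on domains with corners: exact asymptotics of best rational approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study best uniform rational approximation of a function with finitely many branch points on the boundary of a piecewise analytic Jordan domain. We find the exact order of the error. For algebraic functions, and more generally for functions with a polar singular set, we also find the asymptotic constant, which is given by a renormalized minimal condenser capacity. We prove that every near-best approximant has the tapered pole distribution of the lightning method, and we determine the best possible convergence rate of rational Laplace solvers on polygons. The main tool is an excision principle for singular values of Hankel operators.

## 1. Introduction

Let $E_n(f,K)=\inf\|f-r\|_K$, where the norm is uniform and $r$ ranges over complex rational functions of degree at most $n$.

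### Known results

Newman [Ne] discovered root-exponential rational convergence. The sharpest result is Stahl's theorem [St], conjectured by Varga and Carpenter. For noninteger $\alpha>0$, the error of best real rational approximation to $x^\alpha$ on $[0,1]$ is asymptotic to
$$4^{1+\alpha}|\sin\pi\alpha|\,e^{-2\pi\sqrt{\alpha n}}.$$
Stahl also found the distribution of the poles.

Sharp orders are known for classes of Markov functions on an interval or a disc [An, Pe1], and $z^\alpha$ at a cusp is treated in [Pe2]. Widom [Wi] found logarithmic asymptotics for the eigenvalues of related Hankel matrices. Pushnitski and Yafaev [PY] found asymptotic constants on the disc, in BMO, for logarithmic singularities, where the error decays like a power of $n$. When the branch points lie *off* $K$, Gonchar and Rakhmanov [GR], building on work of Stahl, determined $\lim E_n^{1/n}$.

On domains with corners, Gopal and Trefethen [GT] proved root-exponential convergence for convex polygons. Tapered poles were introduced in [TNW, HHT]. On the sector $S_\beta=\{|z|\le1,\ |\arg z|\le\beta\pi/2\}$, Xiang and Yang [XY] proved the bound $O(e^{-\pi\sqrt{2(2-\beta)\alpha n}})$ for $z^\alpha$ that was conjectured in [HHT]. The latest refinements are [XXYZ] and [XZ]. The latter finds the error constant of one explicit sequence and notes that it proves no minimax lower bound.

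These corner results all concern particular constructions. Here we solve the minimax problem itself.

### Setting

Let $K$ be the closure of a bounded Jordan domain. Its boundary consists of finitely many closed regular analytic arcs that meet without cusps. Let $\Phi$ map $\Omega=\hat{\mathbb C}\setminus K$ conformally onto $\{|\zeta|>1\}$, with $\Phi(\infty)=\infty$.

Let $f$ be continuous on $K$ and holomorphic at every point of $K$ except $z_1,\dots,z_m\in\partial K$, where $m\ge1$. The **exterior** angle at $z_j$ is $\lambda_j\pi$, with $0<\lambda_j<2$. Let $\xi$ be $z-z_j$, rotated so that the exterior bisector is the positive axis. On $K$ near $z_j$ take $0<\arg\xi<2\pi$. We always assume:

**(S)** For each $j$, $f$ continues to a bounded holomorphic function on $\{0<|\xi|<r_0,\ -\pi<\arg\xi<3\pi\}$. Its jump satisfies
$$J_j(\xi):=f(\xi)-f(e^{2\pi i}\xi)=c_j\,\xi^{\alpha_j}(\log 1/\xi)^{p_j}(1+o(1))\qquad(\xi\to0,\ |\arg\xi|<\pi),$$
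with $c_j\ne0$, $\alpha_j>0$ and $p_j\in\mathbb R$.

For the exact constant we also assume:

**(G)** There is a compact polar set $E\subset\hat{\mathbb C}$, for example a finite set, such that $f$ continues analytically along every path that starts inside $K$ and avoids $E$.

Both conditions hold for every algebraic function that is continuous on $K$, holomorphic inside, and branched somewhere on $\partial K$.

Put
$$A=\sum_j\frac1{\lambda_j\alpha_j},\qquad \theta_j=\frac1{A\lambda_j\alpha_j},\qquad L_n=\pi\sqrt{\frac{2n}A},\qquad Q(L)=\prod_j\Big(|c_j|\Big(\frac L{e\alpha_j}\Big)^{p_j}\Big)^{\theta_j}.$$

For a compact set $\Gamma\subset\Omega$, let $\operatorname{cap}\Gamma$ be its Green capacity: the mass of the measure on $\Gamma$ whose Green potential is $1$ quasi-everywhere on $\Gamma$. For $g$ holomorphic on $K$, put
$$\mathcal C(g)=\inf\{\operatorname{cap}\Gamma:\ g\text{ extends holomorphically to }\hat{\mathbb C}\setminus\Gamma\}.$$

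Fix for each $j$ a hyperbolic geodesic of $\Omega$ ending at $z_j$. Let $\gamma_j(t_j)$ be its final piece, which runs from distance $t_j$ to $z_j$. For small $\mathbf t=(t_1,\dots,t_m)$ define
$$f_{\mathbf t}(z)=f(z)-\sum_j\frac1{2\pi i}\int_{\gamma_j(t_j)}\frac{J_j(\zeta)\,d\zeta}{z-\zeta}.$$
This moves the branch points slightly off $K$, so $f_{\mathbf t}$ is holomorphic on $K$.

### New results

**Theorem 1.** (a) Under (S), $E_n(f,K)\asymp Q(L_n)e^{-L_n}$.

(b) Under (S) and (G), the finite limit
$$\kappa=\lim_{\mathbf t\to0}\Big[\frac{\pi^2}2\,\mathcal C(f_{\mathbf t})-\sum_j\Big(\frac1{\lambda_j}\log\frac1{t_j}+\log2\Big)\Big]$$
exists, and
$$\boxed{\,E_n(f,K)\sim e^{\kappa/A}\,Q(L_n)\,e^{-\pi\sqrt{2n/A}}\,}$$

**Theorem 2 (tapered clustering is necessary).** Assume (S). Let $\deg r_n\le n$ and $\log\|f-r_n\|_K\sim-L_n$. For each $j$ and $0<u\le1$, the number of poles of $r_n$ in $|z-z_j|\le e^{-uL_n/\alpha_j}$ is
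$$\theta_j(1-u)^2n+o(n).$$
For each $\delta>0$, all but $o(n)$ of these poles satisfy $|\arg\xi|<\delta$.

Thus about $n_j=\theta_jn$ poles go to $z_j$. For $k/n_j$ in a compact subset of $(0,1)$, the $k$th nearest lies at distance
$$\exp\big(-\pi\sqrt{2\lambda_j/\alpha_j}\,(\sqrt{n_j}-\sqrt k)+o(\sqrt n)\big).$$
This is the tapered lightning formula, with the parameter of [HHT, XY].

**Corollary 3 (explicit constants).** Let $f=\sum_jb_j(z-z_j)^{\alpha_j}\log^{p_j}(z-z_j)$, with $b_j\neq0$, noninteger $\alpha_j>0$ and integers $p_j\ge0$. Suppose the points $\Phi(z_j)$ are equally spaced, which is no restriction if $m=1$. Then $|c_j|=2|b_j\sin\pi\alpha_j|$ and
$$\kappa=m\log\frac4m+\sum_j\frac{\log d_j}{\lambda_j},\qquad d_j=\lim_{z\to z_j}\frac{|z-z_j|}{|\Phi(z)-\Phi(z_j)|^{\lambda_j}}.$$
In particular, on every $K$,
$$E_n((z-z_1)^\alpha,K)\sim2|\sin\pi\alpha|\,(4^{\lambda_1}d_1)^\alpha\,e^{-\pi\sqrt{2\lambda_1\alpha n}}.$$
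For $0<\beta<2$ and $\vartheta=1-\beta/2$,
$$E_n(z^\alpha,S_\beta)\sim2|\sin\pi\alpha|\left(\frac{(1+\vartheta)^{1+\vartheta}}{\vartheta^{2\vartheta}(1-\vartheta)^{1-\vartheta}}\right)^{\alpha}e^{-\pi\sqrt{2(2-\beta)\alpha n}}.$$

So the sector approximants of [XY] to $z^\alpha$ and $z^\alpha\log z$ are within a constant factor of the best rational ones. As $\beta\to0$, the last constant tends to half of Stahl's. The interval itself lies outside our setting.

**Corollary 4 (Laplace problems).** Let $K$ be any polygon, with interior angles $\beta_j\pi$. Let $u=\operatorname{Re}f$ be harmonic inside $K$, continuous on $K$, and real-analytic along each closed side. At each vertex, either $f$ is holomorphic, or (S) holds with $p_j=0$ and $\alpha_j=k_j/\beta_j$ for an integer $k_j\ge1$. If some vertex is singular, then
$$\inf_{\deg r\le n}\|u-\operatorname{Re}r\|_K\asymp e^{-\pi\sqrt{2n/A}},\qquad A=\sum_{j\text{ singular}}\frac{\beta_j}{k_j(2-\beta_j)}.$$
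For the standard test problem, the L-shaped region with boundary data $(\operatorname{Re}z)^2$, the optimal error is $\asymp e^{-\pi\sqrt{3n/7}}$.

### Method

We compute the degree needed for accuracy $e^{-L}$. It has order $L^2$, and finding the constant in Theorem 1 amounts to knowing it up to $o(L)$. Excision (§3) separates the corners from the rest of the function at that precision. The corners are analysed directly (§4), and the rest is covered by the Gonchar–Rakhmanov theorem.

Throughout, $\varepsilon=e^{-L}$ with $L\to\infty$, and $C,c$ are positive constants independent of $L$.

## 2. Hankel forms

Let $S=\{s=x+iy:|y|<\pi/2\}$. Let $H^2$ be its Hardy space, with $\|u\|^2=\int_{\partial S}|u|^2|ds|$. Then $\int_{\mathbb R}|u(x+iy)|^2dx\le\|u\|^2$ for each $y$.

We identify $\Omega$ with $S$ by a conformal map $Z:S\to\Omega$. For $g\in C(\partial K)$ put
$$B_g(u,v)=\int_{\partial S}g\,uv\,ds,\qquad u,v\in H^2.$$
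Let $\sigma_0(g)\ge\sigma_1(g)\ge\dots$ be the singular values of this form, and let $N(g,\varepsilon)$ count those exceeding $\varepsilon$.

The $\sigma_n(g)$ do not depend on $Z$. They are the singular values of the Hankel matrix $(g_{i+k+1})_{i,k\ge0}$, where $g_k$ are the Fourier coefficients of $g\circ\Phi^{-1}$. The Adamyan–Arov–Krein theorem [AAK] states that
$$\sigma_n(g)=\min\|g-r-h\|_{L^\infty(\partial K)},\tag{2.1}$$
where $r$ is rational of degree at most $n$ with poles in $\Omega$, and $h\in H^\infty(\Omega)$. Its use for rates of rational approximation follows Parfenov [Pa].

We need a **cutting estimate**. If $g$ extends to a bounded holomorphic function on $S\cap\{x>x_1\}$, then
$$\|B_g\|\le C\sup\{|g(s)|:\ s\in\partial S,\ x\le x_1+1,\ \text{ or }\ s\in S,\ x_1<x<x_1+1\}.\tag{2.2}$$
To prove it, use Cauchy's theorem to replace the part of $\partial S$ to the right of $x'$ by the vertical segment at $x'$. Then average over $x'\in(x_1,x_1+1)$ and apply Cauchy–Schwarz. The mirror image statement also holds.

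**Lemma 5.** If $g$ is continuous on $K$ and holomorphic inside, then
$$\sigma_n(g)\le E_n(g,K)\le C_K\Big(n\sigma_n(g)+\sum_{k\ge n}\sigma_k(g)\Big).$$

*Proof.* The first inequality follows from (2.1). Each diagonal of a matrix has $\ell^1$ norm at most the trace norm, so $\sum_{k\ge1}|g_k|\le2\sum_k\sigma_k(g)$. The $g_k$ with $k\geq 0$ are the Faber coefficients of $g$. The Faber polynomials are uniformly bounded on $K$, because $\partial K$ has bounded rotation [Ga, Ch. I, §6]. Hence $\|g-g_0\|_K\le C\sum_k\sigma_k(g)$.

Apply this to $g-r$, with $r$ optimal in (2.1). Use $\sigma_k(g-r)\le\sigma_n(g)$ for $k<2n$, and $\sigma_k(g-r)\le\sigma_{k-n}(g)$ for $k\ge2n$. ∎

The **Gonchar–Rakhmanov theorem** ([GR, Theorem 1′]; see [BSY, §2] for this formulation) is as follows. If $g$ is holomorphic on $K$ and continues into $\Omega$ along all paths that avoid a compact polar subset of $\Omega$, then
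$$E_n(g,K)^{1/n}\to e^{-2/\mathcal C(g)}.$$
The limit is $0$ when $\mathcal C(g)=0$. We need to allow the polar set to meet $\partial K$.

**Lemma 6.** If $g$ is holomorphic on $K$, then $N(g,e^{-L})=O(L)$. If $g$ also satisfies (G), then $N(g,e^{-L})=\frac12\mathcal C(g)L+o(L)$.

*Proof.* For some $\tau_0>0$ we have $|g_k|\le Ce^{-2\tau_0k}$ for $k\geq 0$. This gives the first claim.

A polar set has zero length. So for almost all small $\tau$, the curve $|\Phi|=e^\tau$ misses $E$, and the Gonchar–Rakhmanov theorem applies on the compact set that this curve bounds. Mark the quantities for that set by $\tau$. Lemma 5 gives $\sigma_n\le E_n\le C(n\sigma_n+\sum_{k\ge2n}E_k)$ on that set, so $\sigma_n^{1/n}$ and $E_n^{1/n}$ have the same limit. Hence $N_\tau(e^{-L})=\frac12\mathcal C_\tau L+o(L)$.

We have $\mathcal C_\tau\ge\mathcal C$, and the capacity of a fixed $\Gamma$ is continuous at $\tau=0$. Therefore $\mathcal C_\tau\to\mathcal C$.

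The new Hankel matrix is the old one multiplied on both sides by $\operatorname{diag}(e^{\tau(k+1/2)})$. Thus $N\le N_\tau$. For $\tau<\tau_0$ and large $L$, truncating either matrix to size $k_0=\lceil2L/\tau_0\rceil$ changes it by at most $e^{-L}$ in norm. Thus $N_\tau(3e^{2\tau k_0-L})\le N(e^{-L})$. Divide by $L$, let $L\to\infty$, and then let $\tau\to0$. ∎

**Lemma 7.** Let $\Gamma$ be the image of a star $\{w:w^m\in[0,r]\}$, $0<r<1$, under a conformal map of the unit disc onto $\Omega$. Suppose $g$ is holomorphic off $\Gamma$ and has a nonzero jump almost everywhere on $\Gamma$. Then $\mathcal C(g)=\operatorname{cap}\Gamma$.

*Proof.* This is the usual length–area argument. Let $u$ be the equilibrium potential of $\Gamma$. The two gradient lines of $u$ that leave a point of $\Gamma$ form a cross-cut of $\Omega$, and by symmetry they carry equal flux.

If $g$ extends holomorphically off another compact set $\Gamma'$, almost every such cross-cut meets $\Gamma'$, because the jump is nonzero. So a function $u'\in C_c^\infty(\Omega)$ equal to $1$ on $\Gamma'$ has variation at least $2$ along almost every cross-cut. Integration against the flux gives $\int|\nabla u'||\nabla u|\ge\int|\nabla u|^2$. Cauchy–Schwarz and Dirichlet's principle give $\operatorname{cap}\Gamma'\ge\operatorname{cap}\Gamma$. ∎

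For a finite complex measure $\mu$ on $\mathbb R$, let $\sigma_n(\mu)$ and $N(\mu,\varepsilon)$ refer to the form $\int uv\,d\mu$ on $H^2$. The antiunitary map $v\mapsto v^*$, where $v^*(s)=\overline{v(\bar s)}$, turns it into $\int u\bar v\,d\mu$. So for positive measures, $\sigma_n$ is monotone in $\mu$. The next lemma is a version of known inequalities for sectorial matrices [DL].

**Lemma 8.** If $\operatorname{Re}\mu\ge\frac12|\mu|$, then $\sigma_n(\operatorname{Re}\mu)\le\sigma_n(\mu)\le3\sigma_n(|\mu|)$.

*Proof.* The operator of the form is $T=R^*WR$. Here $R:H^2\to L^2(|\mu|)$ is restriction, $\|W\|\le1$ and $\operatorname{Re}W\ge\frac12$. The first inequality follows from $\|Tu\|\|u\|\ge\operatorname{Re}\langle Tu,u\rangle$ and the min–max principle.

Choose an orthogonal projection $P$ of rank at most $n$ with $\|(1-P)R\|^2=\sigma_n(|\mu|)$. Put $W'=W-WP(PWP)^{-1}PW$, with the inverse taken on the range of $P$. Then $\|W'\|\le3$ and $W'P=PW'=0$. So $\|R^*W'R\|\le3\sigma_n(|\mu|)$, while $T-R^*W'R$ has rank at most $n$. ∎

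Finally we recall some classical formulas. On the real axis, the Green function of $S$ is $G(x-t)$, where $G(x)=\log\coth(|x|/2)$ and $\int G=\pi^2/2$. Put $\varpi(x)=(1-e^{-2x})^{-1/2}$. For $I=[x_1,x_2]$ and $k=e^{-|I|}$, the measure with Green potential $1$ on $I$ is
$$d\nu_I=\frac{\varpi(x-x_1)\varpi(x_2-x)}{\pi\mathbf K(k)}\,dx,$$
where $\mathbf K$ is the complete elliptic integral. Indeed, with $w=e^{x_1-s}$, the integral $\int dw/\sqrt{(1-w^2)(w^2-k^2)}$ maps the upper half of $S$ onto a rectangle.

Since $\frac\pi2\le\mathbf K(k)\le\frac\pi2(1-k^2)^{-1/2}$, we obtain
$$d\nu_I\ge\frac2{\pi^2}\varpi(x-x_1)\,dx\ \text{ on }I,\qquad \frac{\pi^2}2\operatorname{cap}I=|I|+2\log2+o(1)\quad(|I|\to\infty).\tag{2.3}$$
Letting $x_2\to\infty$, and by direct integration, we also obtain
$$\frac2{\pi^2}\int_0^\infty G(x-t)\varpi(t)\,dt=1\quad(x\ge0),\qquad\int_0^\infty(\varpi-1)\,dx=\log2.\tag{2.4}$$

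## 3. Excision

The next lemma says that the cost of adding a singularity hardly depends on singularities at the other end of a long strip. The middle symbol $g_0$ is arbitrary.

**Lemma 9 (excision).** Let $g_-,g_0,g_+\in C(\partial K)$ and $x_2-x_1\ge4$. Suppose $g_-$ extends holomorphically to $S\cap\{x>x_1\}$ and $g_+$ to $S\cap\{x<x_2\}$. Suppose $g_\pm$ and these extensions are bounded by $H$. Let $M$ be a positive multiple of $4$, and put $\delta=C_0He^{-M(x_2-x_1)/4}$, where $C_0$ is a suitable absolute constant. Then for every $\eta>0$,
$$N(g_-+g_0+g_+,\eta+\delta)+N(g_0,\eta+\delta)\le N(g_-+g_0,\eta)+N(g_0+g_+,\eta)+8M,$$
$$N(g_-+g_0,\eta+\delta)+N(g_0+g_+,\eta+\delta)\le N(g_-+g_0+g_+,\eta)+N(g_0,\eta)+8M.$$

The proof uses a meromorphic version of the rotation trick from relative index theory [Bu].

*Proof.* Put
$$\tau(s)=\frac1{1+e^{-M(s-(x_1+x_2)/2)}},\qquad U=\frac1{1+\tau^2}\begin{pmatrix}1-\tau^2&-2\tau\\2\tau&1-\tau^2\end{pmatrix}.$$
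Then $U^TU=I$. Since $4$ divides $M$, $\tau$ is real on $\partial S$, so $U$ is unitary there. The matrix $U$ has exactly $M$ simple poles in $S$, at the points where $\tau=\pm i$.

Let $b$ be the Blaschke product with zeros at these poles. The maps $u\mapsto bu$ and $u\mapsto bUu$ are isometries of $H^2\oplus H^2$ into itself. Both ranges contain $b^2(H^2\oplus H^2)$, so both have codimension at most $4M$.

Let $P_1,P_2$ be the coordinate projections, and set
$$F=g_0I+g_-P_1+g_+P_2,\qquad F'=g_0I+(g_-+g_+)P_1.$$
Then
$$U^TFU-F'=g_-(U^TP_1U-P_1)+g_+(U^TP_2U-P_1).$$
The first bracket vanishes at $\tau=0$, so it is $O(e^{-M(x_2-x_1)/4})$ for $x\le x_1+1$. The second vanishes at $\tau=1$ and satisfies the same bound for $x\ge x_2-1$. After multiplication by $b^2$, both brackets are bounded and holomorphic in $S$.

Write $B_F(u,v)=\int_{\partial S}u^TFv\,ds$. By (2.2) and its mirror image,
$$|B_F(bUu,bUv)-B_{F'}(bu,bv)|\le\delta\|u\|\|v\|.$$
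Restricting a form to a subspace of codimension at most $4M$ does not raise its counting function, and lowers it by at most $8M$. Since $F$ and $F'$ are diagonal, both inequalities follow. ∎

## 4. A single branch point

Fix $j$ and drop it from the notation. Choose $Z$ to map $\mathbb R$ onto the chosen geodesic, with $Z(+\infty)=z_j$. By the Lichtenstein–Warschawski theorem [Po, Theorem 3.9],
$$\xi(Z(s))=\rho\,e^{-\lambda s}(1+o(1))\qquad(x\to+\infty)\tag{4.1}$$
for some $\rho>0$. Schwarz reflection in the two analytic sides extends $Z$ and (4.1) to $|y|<\pi$ for large $x$. By Cauchy's estimates, (4.1) may be differentiated in any narrower strip.

Fix $\eta\in(0,1)$ with $\lambda(\pi/2+2\eta)<\pi$. By (S), for $|y|\le\pi/2+\eta$ we have
$$J=\omega\,e^{\ell(s)}(1+o(1)),\qquad \ell(s)=\log(|c_j|\rho^\alpha\lambda^p)+p\log s-as,\qquad a=\lambda\alpha,$$
where $|\omega|=1$. In this section we multiply by $\bar\omega$ and so assume $\omega=1$.

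Fix a large $x_0$, common to all corners. We require that the regions $Z_j(S\cap\{x>x_0-2\})$ be small and disjoint, and that $\operatorname{Re}J\ge\frac12|J|>0$ on $[x_0,\infty)$.

Put $k_z(s)=Z'(s)/(z-Z(s))$. We use two bounds.

* **(K1)** For real $t\ge x_0$, we have $|k_z(t)|\le C$ unless $z\in Z(\{|s-t|<1\})$. This follows from Koebe's one-quarter theorem.
* **(K2)** Let $z=Z(s_0)$ with $s_0\in\partial S$. For $x$ large and $|y|\le\pi/2+\eta$, the only possible pole of $k_z$ is a simple one at $s_0$, with residue $-1$. Moreover $|k_z(s)|\le C$ when $|s-s_0|\ge\eta/2$.

To see (K2), note that $|Z'(s)|\asymp|Z(s)-z_j|$. The bound is therefore clear unless $|z-z_j|$ and $|Z(s)-z_j|$ are comparable. In that case use (4.1) and $\lambda(\pi+\eta)<2\pi$.

For a finite measure $\nu$ on $[x_0,\infty)$, let $T\nu(z)=\frac1{2\pi i}\int k_z\,d\nu$. By (K1), $T\nu$ is continuous on $K$. By Cauchy's formula, $B_{T\nu}(u,v)=\int uv\,d\nu$.

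Let $\mu=J\,dx$ on $[x_0,\infty)$. Then $T\mu$ has the same jump as $f$. It is bounded for $x>x_0+2$, by (K1) and a local deformation of the ray. Hence **$f-T\mu$ is bounded and holomorphic in $S\cap\{x>x_0+2\}$**, and its singularity at $z_j$ is removable.

Define $\mathcal W(L)$ by
$$\begin{aligned}\pi^2\mathcal W(L)&=\int_{x_0}^{L/a}(L+\ell(x))\,dx+L\log2\\&=\frac{L^2}{2a}+\frac La\log\Big(|c_j|\Big(\frac L{e\alpha}\Big)^p\Big)+L\Big(\frac{\log\rho}\lambda-x_0+\log2\Big)+O(1).\end{aligned}\tag{4.2}$$

### The lower bound

**Proposition 10.** $N(\mu,\varepsilon)\ge\mathcal W(L)-o(L)$.

*Proof.* We construct a smaller weight that has a nearly circular error curve, in the spirit of [Tr]. Fix $\delta>0$. Put $X=L/a-L^{1/4}$ and $I=[x_0,X]$.

*Step 1: the weight.* Let $h_0$ equal $\ell$ on $I$, extended continuously by constants. Let $\psi$ be the piecewise linear function that equals $0$ on $[x_0+2\sqrt L,X-2\sqrt L]$ and $1$ outside $I'=[x_0+\sqrt L,X-\sqrt L]$. Put $h=h_0-\delta-C_1\psi$.

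Let $v$ be the outer function on $S$ that is positive on $\mathbb R$ and has $|v(x\pm i\pi/2)|=e^{h(x)}$. Transplanted to the disc, it is continuous and zero-free up to the boundary. On $\mathbb R$ we have $\log v=P*h$, where $P(x)=1/(\pi\cosh x)$.

The function $P*h_0-\ell$ is bounded on $I$ and is $o(1)$ on $I'$. The same holds for $\log\operatorname{Re}J-\ell$. Also $P*\psi\ge\frac12$ on $I\setminus I'$. So for a large fixed $C_1$ and all large $L$,
$$v\le\operatorname{Re}J\ \text{ and }\ \log v\ge\ell-C\ \text{ on }I,\qquad\log v\ge\ell-2\delta\ \text{ on }[x_0+3\sqrt L,X-3\sqrt L].$$
Moreover $L+h\ge cL^{1/4}$ everywhere.

Since $\nu_I(I)\to\infty$, we can choose $L'\in[L-2\delta,L-\delta]$ so that $\int(L'+\log v)\,d\nu_I=2k$ with $k$ an integer. The integrand is positive, so (2.3) and (2.4) give
$$k\ge\frac1{\pi^2}\int_I(L'+\log v)\,\varpi(x-x_0)\,dx\ge\mathcal W(L)-C\delta L-o(L).\tag{4.3}$$

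*Step 2: the error function.* Let $u>0$ be the bounded harmonic function on $S\setminus I$ that equals $0$ on $I$ and $L'+h$ on $\partial S$. It is subharmonic in $S$. Hence $u=L'+\log|v|-G\tau$, where $G\tau$ is the Green potential of a positive measure $\tau$ on $I$. By reciprocity,
$$\tau(I)=\int G\tau\,d\nu_I=2k.$$
The measure $\tau$ has no atoms. By reflection and Hopf's lemma, it has a positive analytic density inside $I$.

Thus $q=e^{-u-i\tilde u}$ is single-valued in $S\setminus I$, and $|q|<1$ there. Normalize it to be positive on $(X,\infty)$. Its winding number on $\partial S$ is $-2k$. Its values on the upper and lower sides of $I$ are
$$q_\pm(x)=e^{\mp i\pi\tau([x,X])}.$$
So $q_+q_-=1$, and $q=1$ at both endpoints. The equation $q_\pm=-1$ has exactly $k$ solutions, all simple.

Let $\varsigma=\big(\tanh\frac{s-x_0}2\tanh\frac{s-X}2\big)^{1/2}$, positive on $(X,\infty)$. It is unimodular on $\partial S$ with winding number $1$, and $\varsigma_\pm=\pm i|\varsigma|$ on $I$. Put
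$$g=i\varsigma v\,\frac q{1+q}.$$
The lower boundary value of $g$ on $I$ minus the upper one is $|\varsigma|v$. So with $\nu=|\varsigma|v\,dx$ on $I$, the function $g-T\nu$ is meromorphic in $S$ with $k$ simple poles. Therefore $N(g,\varepsilon)\le N(\nu,\varepsilon)+k$.

*Step 3: counting.* On $\partial S$ we have $|g|=(1+o(1))e^{-L'}>\varepsilon$, and $g$ has winding number $1-2k$. The Toeplitz operator with symbol $g$ therefore has a kernel of dimension at least $2k-1$. On that kernel the Hankel operator is multiplication by $g$. So $N(g,\varepsilon)\ge2k-1$.

Since $\nu\le\operatorname{Re}\mu$, Lemma 8 gives $N(\mu,\varepsilon)\ge N(\nu,\varepsilon)\ge k-1$. Now use (4.3) and let $\delta\to0$. ∎

### The upper bound

Lemma 5 loses a power of $L$, so singular values alone do not give the constant for $E_n$. We spend the allowed error $\varepsilon$ on an explicit discretization very close to the corner. What remains can then be approximated far more accurately at negligible extra cost.

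**Proposition 11.** For large $L$ there is a measure $\tilde\mu$ on $[x_0,\infty)$ with the following properties.

1. It equals $\mu$ on $[x_0,L^{2/3}]$ and has total variation $O(1)$. It consists of $O(L^2)$ atoms and a uniformly bounded density on $[x_0,L]$.
2. On $\partial S$, uniformly, $|T\mu-T\tilde\mu|\le\varepsilon\,\mathbf 1_{\{x>x_0\}}+o(\varepsilon)$.
3. $N(\tilde\mu,\varepsilon L^{-3})\le\mathcal W(L)+o(L)$.

*Proof.* Put $D=L^{2/3}$ and $X=L/a+L^{1/4}$, and define
$$\Lambda(s)=L+\ell(s)+L^{1/3}e^{(s-L/a)/\sqrt L},\qquad\phi(s)=\frac2\pi\int_{x_0}^s\Lambda,\qquad q=e^{i\phi}.$$
On the rectangle $\mathcal R=\{x_0\le x\le X+3,\ |y|\le\pi/2+\eta\}$,
$$\max\{L^{1/4},\,L+\operatorname{Re}\ell\}\le\operatorname{Re}\Lambda\le2L,\qquad|\operatorname{Im}\Lambda|\le C.\tag{4.4}$$
For the bound $L^{1/4}$, use $L+\operatorname{Re}\ell$ when $x\le L/a-\sqrt L$, and the last term of $\Lambda$ otherwise.

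We have $\operatorname{Im}\phi(x+iy)=\frac2\pi\int_0^y\operatorname{Re}\Lambda(x+it)\,dt$. So all solutions $t_k$ of $q=1$ in $\mathcal R$ are real, and they have density $\Lambda/\pi^2$. They are a modification of the tapered lightning poles. Choose $X_1\in[D,D+1]$ and $X_2\in[X+1,X+2]$ with $q(X_1)=q(X_2)=-1$.

Let
$$\chi(s)=\pi^{-1/2}\int_{-\infty}^{L^{-1/8}(s-2D)}e^{-t^2}dt.$$
Then $0<\chi<1$ on $\mathbb R$, and $|\chi|\le1+o(1)$ on $\mathcal R$. Since $L^{-1/4}D^2=L^{13/12}$, on $\mathcal R$ we have $|\chi|\le\varepsilon^2$ for $x\le D+2$, and $|1-\chi|\le\varepsilon^2$ for $x\ge3D$. Define
$$\tilde\mu=J\mathbf 1_{[x_0,X_1]}dx+(1-\chi)J\mathbf 1_{[X_1,3D]}dx+\sum_{X_1<t_k<X_2}\frac{\pi^2\chi(t_k)J(t_k)}{\Lambda(t_k)}\,\delta_{t_k}.$$
Property 1 is immediate.

*Property 2.* Let $z=Z(s_0)$ with $s_0\in\partial S$, and put $F=\chi Jk_z$. We have $|J|\le\varepsilon e^{-cL^{1/4}}$ for $x\ge X$, with exponential decay beyond that point. So (K1) gives
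$$2\pi i\,(T\tilde\mu-T\mu)(z)=\sum_{X_1<t_k<X_2}\frac{\pi^2F(t_k)}{\Lambda(t_k)}-\int_{X_1}^{X_2}F\,dx+o(\varepsilon).$$

Put $\Theta=q/(q-1)$ for $y>0$ and $\Theta=1/(q-1)$ for $y<0$. Take the rectangle $\mathcal R\cap\{X_1\le x\le X_2\}$, and add the disc $|s-s_0|<\eta/2$ if that disc meets it. Let $\mathcal L$ be the boundary of the resulting set. By the residue theorem,
$$(T\tilde\mu-T\mu)(z)=(\chi J\Theta)(s_0)+\frac1{2\pi i}\int_{\mathcal L}F\Theta\,ds+o(\varepsilon),\tag{4.5}$$
where the first term is present only if the disc was added. By (K2), $|k_z|\le C$ on $\mathcal L$.

We have $|\Theta|\le(e^{|\operatorname{Im}\phi|}-1)^{-1}$. For $x\ge D-1$ we also have $\operatorname{Re}\ell(x+iy)=\ell(x)+o(1)$. For such $x$, (4.4) gives
$$|J\Theta|\le(1+o(1))\varepsilon\ \text{ on }|y|=\tfrac\pi2,\qquad|J\Theta|\le\varepsilon e^{-cL^{1/4}}\ \text{ on }|y|=\tfrac\pi2+\eta.$$
So the first term of (4.5) is at most $(1+o(1))\varepsilon$. The horizontal sides have length $O(L)$ and contribute $o(\varepsilon)$.

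On the vertical sides, (4.4) and $q(X_i)=-1$ give $|\Theta|=|1+e^\zeta|^{-1}$ with $|\operatorname{Im}\zeta|\le\operatorname{Re}\zeta$. Hence $|\Theta|\le1$ there. The same bound holds on the circular arc, where $|y|>1$. The left end contributes $o(\varepsilon)$ because $|\chi|\le\varepsilon^2$. The right end contributes $o(\varepsilon)$ because $J=o(\varepsilon)$. This proves property 2.

*Property 3.* Let $b$ be a finite product of factors $\tanh\frac{s-t}2$ with real $t$. Its zeros are all the $t_k\in[x_0,X_2]$, together with further points placed according to the density
$$\frac L{\pi^2}\big(\varpi(t-x_0)-1\big)+L^{1/4}\mathbf 1_{[x_0,3D]}(t),\qquad t>x_0.$$
Let $w$ be this density plus $\pi^{-2}\Lambda\mathbf 1_{[x_0,X_2]}$. We place the points so that the counting function of the zeros differs from $\int_{x_0}^tw$ by at most $2$. By (2.4), $\deg b=\mathcal W(L)+o(L)$.

The function $G_L=\min(G,6\log L)$ has total variation $12\log L$. Since $w\le CL(1+(t-x_0)^{-1/2})$, we have $(G-G_L)*w=o(1)$ uniformly. Integration by parts therefore gives
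$$-\log|b(x)|\ge(G*w)(x)-C\log L.$$
For $x\in[x_0,3D]$ and $t\in[x_0,X_2]$ we have $\Lambda(t)\ge L-ax-a|t-x|-C\log L$. With (2.4), this yields
$$-2\log|b(x)|\ge L-ax+cL^{1/4}-C\log L\qquad(x_0\le x\le3D).$$
So $|b^2J|\le\varepsilon e^{-cL^{1/4}}$ on the support of the density of $\tilde\mu$, while $b$ vanishes at its atoms. Hence
$$\int|bu|^2\,d|\tilde\mu|\le\varepsilon e^{-cL^{1/4}}\|bu\|^2\qquad(u\in H^2).$$
The subspace $bH^2$ has codimension $\deg b$, and $\operatorname{Re}\tilde\mu\ge\frac12|\tilde\mu|$. The min–max principle and Lemma 8 give property 3. ∎

## 5. Proof of Theorem 1

Let $n(\varepsilon)=\min\{n:E_n(f,K)\le\varepsilon\}$. Then $N(f,\varepsilon)\le n(\varepsilon)$. Put
$$\mathcal M(L)=\frac A{\pi^2}\Big(\frac{L^2}2+L\log Q(L)\Big),\qquad Y(\mathbf t)=\sum_j\Big(\frac1{\lambda_j}\log\frac1{t_j}+\log2\Big).$$
Fix a small $\mathbf t$. We write $\epsilon(\mathbf t)$ for quantities that are independent of $L$ and tend to $0$ with $\mathbf t$.

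We have $\gamma_j(t_j)=Z_j([R_j,\infty))$, where $R_j=\lambda_j^{-1}\log(\rho_j/t_j)+\epsilon(\mathbf t)$. Split
$$T\mu_j=h_j+g_j,\qquad T\tilde\mu_j=h_j+\tilde g_j,$$
where $h_j$ is the transform of $\mu_j$ restricted to $[x_0,R_j]$. Then $f=f_{\mathbf t}+\sum g_j$. Put $\tilde f=f_{\mathbf t}+\sum\tilde g_j$.

*Step 1: the overlaps.* By Lemma 8, the singular values of $h_j$ are comparable to those of Lebesgue measure on $[x_0,R_j]$. The transform of that measure is
$$\frac1{2\pi i}\log\frac{z-Z_j(x_0)}{z-Z_j(R_j)}.$$
Lemmas 6 and 7 and (2.3) give
$$\pi^2N(h_j,e^{-L})=(R_j-x_0+2\log2+\epsilon(\mathbf t))L+o(L).$$
Combined with (4.2), this shows that whenever $\log\varepsilon_j\sim-L$,
$$\sum_j\big(\mathcal W_j(L)-N(h_j,\varepsilon_j)\big)=\mathcal M(L)-\pi^{-2}Y(\mathbf t)L+\epsilon(\mathbf t)L+o(L).\tag{5.1}$$

*Step 2: excision.* Let $f^{(j)}=f_{\mathbf t}+\sum_{i\le j}g_i$. Apply Lemma 9 in the coordinate $Z_j$, with
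$$g_-=f^{(j-1)}-h_j,\qquad g_0=h_j,\qquad g_+=g_j,\qquad x_1=x_0+2,\qquad x_2=R_j-1.$$
Here $g_-=f-T\mu_j-\sum_{i>j}g_i$. By (K1) and the properties of $f-T\mu_j$, the hypotheses hold with $H$ independent of $L$. They still hold if every $g_i$ in $f^{(j-1)}$ and $g_+$ is replaced by $\tilde g_i$. We can take $M\le CL/R_j$ so that $\delta\le\varepsilon^2$.

Sum the second inequality of Lemma 9 over $j$, at levels $\varepsilon+O(\varepsilon^2)$. Proposition 10 and (5.1) give
$$N(f,\varepsilon)\ge N(f_{\mathbf t},2\varepsilon)+\mathcal M(L)-\pi^{-2}Y(\mathbf t)L-\epsilon(\mathbf t)L-o(L).\tag{5.2}$$
Sum the first inequality with the $\tilde g_i$, at levels $\varepsilon L^{-3}+(j-1)\varepsilon^2$. Proposition 11 and (5.1) give
$$\tilde n:=N(\tilde f,2\varepsilon L^{-3})\le N(f_{\mathbf t},\varepsilon L^{-3})+\mathcal M(L)-\pi^{-2}Y(\mathbf t)L+\epsilon(\mathbf t)L+o(L).\tag{5.3}$$

*Step 3: rational approximants.* A Blaschke product with a $k$-fold zero at each integer of $[0,L+1]$ has modulus at most $2^{-k}$ on $[x_0,L]$. Together with property 1 of Proposition 11 and Lemma 6, this shows that $\sigma_i(\tilde f)\le C2^{-k}$ for $i\ge C(L^2+Lk)$.

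Hence $\sum_{i\ge C'L^2}\sigma_i(\tilde f)\le\varepsilon^2$ for a suitable $C'$. Since $\tilde n=O(L^2)$, Lemma 5 gives $E_{\tilde n}(\tilde f,K)=O(\varepsilon/L)$.

The boundary arcs $\{x>x_0\}$ belonging to different corners are disjoint. So property 2 and the maximum principle give $\|f-\tilde f\|_K\le(1+o(1))\varepsilon$. Therefore $E_{\tilde n}(f,K)\le(1+o(1))\varepsilon$.

Replacing $L$ by $L+\delta$ absorbs the factor $1+o(1)$ and changes $\mathcal M$ by $O(\delta L)$. Since $\delta>0$ is arbitrary,
$$n(\varepsilon)\le N(f_{\mathbf t},\varepsilon L^{-4})+\mathcal M(L)-\pi^{-2}Y(\mathbf t)L+\epsilon(\mathbf t)L+o(L).\tag{5.4}$$

*Step 4: conclusion.* By (5.2), (5.4) and the first part of Lemma 6,
$$n(e^{-L})=\mathcal M(L)+O(L).\tag{5.5}$$

Now assume (G). Continuing $g_j$ across $\gamma_j(t_j)$ adds $\pm J_j$, which is a difference of two branches of $f$. These branches are reached along paths that avoid $E$, because a polar set does not disconnect a domain. So $f_{\mathbf t}$ satisfies (G), once the endpoints of the arcs are added to $E$.

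Put $\kappa_{\mathbf t}=\frac{\pi^2}2\mathcal C(f_{\mathbf t})-Y(\mathbf t)$. By Lemma 6, (5.2) and (5.4), the upper and lower limits of $\pi^2(n(e^{-L})-\mathcal M(L))/L$ both lie within $\epsilon(\mathbf t)$ of $\kappa_{\mathbf t}$. These limits do not depend on $\mathbf t$. So they coincide, $\kappa_{\mathbf t}$ converges to their common value $\kappa$, and
$$n(e^{-L})=\mathcal M(L)+\pi^{-2}\kappa L+o(L).\tag{5.6}$$

Finally take $L=L_n-\log Q(L_n)+b$, with $b\in\mathbb R$ fixed. Then $\mathcal M(L)=n+\pi^{-2}AbL_n+o(L_n)$. By (5.5), for large $n$ we have $n(e^{-L})>n$ when $b$ is large and positive, and $n(e^{-L})<n$ when $b$ is large and negative. This proves (a). By (5.6), the change occurs at $b=-\kappa/A$. This proves (b). ∎

The proof also shows that the singular values $\sigma_n(f)$ satisfy the same estimates as $E_n(f,K)$.

## 6. Proof of Theorem 2

Put $L=L_n$ and work in the coordinate $Z_j$. Let $s_k=x_k+iy_k$ be the poles of $r_n$, and let $b$ be the Blaschke product with these zeros. For real $t$, let $v_t(s)=e^{-(s-t)^2}$.

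Since $br_n\in H^\infty$, we have $B_{r_n}(bv_t,b^*v_t)=0$. Hence $|B_f(bv_t,b^*v_t)|\le C\|f-r_n\|_K$. Cutting the contour as in (2.2) shows that $f-T\mu$ contributes $O(e^{-t^2/2})$ to this form. So for $t\ge L^{2/3}$,
$$\Big|\int|b|^2v_t^2\,d\mu\Big|\le e^{-L+o(L)}.$$
Since $\operatorname{Re}(\bar\omega J)\ge\frac12|J|$, it follows that $\int_t^{t+1}|b|^2dx\le e^{-L+at+o(L)}$, uniformly for $L^{2/3}\le t\le L/a$. Let $G_S$ be the Green function of $S$. Jensen's inequality gives
$$\sum_k\int_t^{t+1}G_S(x,s_k)\,dx\ge\tfrac12(L-at)-o(L).\tag{6.1}$$

We have $\int_{\mathbb R}G_S(x,s_k)\,dx=\frac{\pi^2}2(1-\frac2\pi|y_k|)$, and $G_S(x,s_k)\le Ce^{-|x-x_k|}$ for $|x-x_k|\ge1$.

Fix $0<u_1<u_2\le1$. Sum (6.1) over consecutive unit intervals in $[u_1L/a+\sqrt L,\ u_2L/a-\sqrt L]$. The poles with $ax_k/L\notin[u_1,u_2]$ contribute $o(1)$ in total. Since $L^2/(\pi^2a)=2\theta_jn$, we obtain
$$\sum_{u_1\le ax_k/L\le u_2}\Big(1-\frac2\pi|y_k|\Big)\ge\theta_jn\int_{u_1}^{u_2}2(1-u)\,du-o(n).$$

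This holds for every corner and every such interval. But $\sum_j\theta_j\int_0^12(1-u)\,du=1$, and there are at most $n$ poles. So all these inequalities are equalities up to $o(n)$, and they remain so when the weights $1-\frac2\pi|y_k|$ are replaced by $1$. It also follows that only $o(n)$ poles have $ax_k>L$. By (4.1), this is the assertion. ∎

## 7. Proofs of the corollaries

**Corollary 3.** Use the geodesics from $\infty$ to the $z_j$, and cut them at $|\Phi|=1+\delta$. Then $t_j\sim d_j\delta^{\lambda_j}$. The function $f_{\mathbf t}$ is holomorphic off a symmetric star centred at $\infty$, so Lemma 7 applies.

The map $w\mapsto w^m$ shows that the capacity of this star is $m$ times that of $[0,(1+\delta)^{-m}]$ in the unit disc. In $S$, this segment has length $\log\frac2{m\delta}+o(1)$. By (2.3),
$$\frac{\pi^2}2\,\mathcal C(f_{\mathbf t})=m\log\frac8{m\delta}+o(1).$$
Subtracting $Y(\mathbf t)$ gives the stated value of $\kappa$.

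For the sector, put $w=(\Phi-\Phi(0))/(\Phi+\Phi(0))$. The Schwarz–Christoffel formula for $\log z$ as a function of $v=w^2$ is
$$d\log z=\frac{\sqrt{\vartheta^2+(1-\vartheta^2)v}}{v(1-v)}\,dv.$$
It integrates to
$$z=\Big(\frac{y-\vartheta}{y+\vartheta}\Big)^{\vartheta}\frac{y+1}{y-1},\qquad y=\sqrt{\vartheta^2+(1-\vartheta^2)w^2}.$$
As $w\to0$, we get $|z|\sim\big(\frac{1-\vartheta^2}{4\vartheta^2}\big)^\vartheta\frac{1+\vartheta}{1-\vartheta}|w|^{2\vartheta}$ and $|w|\sim\frac12|\Phi-\Phi(0)|$. With $\lambda_1=2\vartheta$, this gives the stated value of $4^{\lambda_1}d_1$. ∎

**Corollary 4.** Transplanted to the disc, the boundary data are Hölder continuous. So $f$ is continuous on $K$ by Privalov's theorem. By reflection, $f$ is holomorphic across the open sides.

Place a vertex at $0$, with sides $\arg z=0$ and $\arg z=\beta\pi$. Let $\varphi_0,\varphi_1$ be holomorphic near $0$ and equal to the data on these sides. The reflection formulas
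$$f(z)=2\varphi_0(z)-\overline{f(\bar z)},\qquad f(z)=2\varphi_1(z)-\overline{f(e^{2\pi i\beta}\bar z)}$$
continue $f$ to the logarithmic surface over a punctured disc. In every finite sector, $f(z)\to f(0)$ as $z\to0$.

The same formulas show that $f(e^{2\pi i\beta}z)-f(z)$ is single-valued. Hence the jump $J$ is invariant under rotation by $2\pi\beta$. So $J$ is a holomorphic function of $z^{1/\beta}$ that vanishes at $0$. Either $J\equiv0$ and $f$ is holomorphic at the vertex, or (S) holds with $\alpha=k/\beta$ and $p=0$.

The upper bound now follows from Theorem 1(a). For the lower bound we use Radon's theorem [Kr, §6.5]: every real continuous function $\varphi$ on $\partial K$ is the boundary value of a double-layer potential with a continuous real density $\tau$ satisfying $\|\tau\|_\infty\le C\|\varphi\|_\infty$.

Take $\varphi=u-\operatorname{Re}r$. Then $f-r$ equals the Cauchy integral of $\tau$, up to a constant. So $f-r-\tau$ is the boundary function of an element of $H^\infty(\Omega)$. By (2.1), $\sigma_n(f)\le C\|u-\operatorname{Re}r\|_K$, and §5 showed that $\sigma_n(f)\asymp e^{-L_n}$.

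For the L-shaped region, $w=u-(\operatorname{Re}z)^2$ satisfies $\Delta w=-2$ and vanishes on $\partial K$. Suppose that at some vertex $f$ is holomorphic or $k_j\ge2$. Expanding the Cauchy integral of $J$ shows that $f$ is then a polynomial plus $O(|\xi|^\gamma)$, for every $\gamma<2/\beta_j$.

At a right angle, the quadratic Taylor polynomial of $w$ would vanish on two perpendicular rays and have Laplacian $-2$, which is impossible. At the reentrant corner we would get $w=O(|\xi|)$. But the maximum principle gives $w\ge c|\xi|^{2/3}$ on the interior bisector.

So every $k_j$ equals $1$, and $A=5\cdot\frac13+3=\frac{14}3$. ∎

## References

[AAK] V. M. Adamyan, D. Z. Arov, M. G. Krein, Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur–Takagi problem, *Mat. Sb.* 86 (1971).

[An] J.-E. Andersson, Best rational approximation to Markov functions, *J. Approx. Theory* 76 (1994).

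[BSY] L. Baratchart, H. Stahl, M. Yattselev, $n$-th root optimal rational approximants to functions with polar singular set, arXiv:2405.16308.

[Bu] U. Bunke, A K-theoretic relative index theorem and Callias-type Dirac operators, *Math. Ann.* 303 (1995).

[DL] S. Drury, M. Lin, Singular value inequalities for matrices with numerical ranges in a sector, *Oper. Matrices* 8 (2014).

[Ga] D. Gaier, *Lectures on Complex Approximation*, Birkhäuser, 1987.

[GR] A. A. Gonchar, E. A. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, *Math. USSR-Sb.* 62 (1989).

[GT] A. Gopal, L. N. Trefethen, Solving Laplace problems with corner singularities via rational functions, *SIAM J. Numer. Anal.* 57 (2019).

[HHT] A. Herremans, D. Huybrechs, L. N. Trefethen, Resolution of singularities by rational functions, *SIAM J. Numer. Anal.* 61 (2023).

[Kr] R. Kress, *Linear Integral Equations*, 3rd ed., Springer, 2014.

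[Ne] D. J. Newman, Rational approximation to $|x|$, *Michigan Math. J.* 11 (1964).

[Pa] O. G. Parfenov, Estimates of the singular numbers of the Carleson embedding operator, *Mat. Sb.* 131 (1986).

[Pe1] A. A. Pekarskii, Best uniform rational approximations of Markov functions, *Algebra i Analiz* 7 (1995).

[Pe2] A. A. Pekarskii, Approximation to the function $z^\alpha$ by rational fractions in a domain with zero external angle, *Mat. Zametki* 91 (2012).

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[PY] A. Pushnitski, D. Yafaev, Best rational approximation of functions with logarithmic singularities, arXiv:1601.00882.

[St] H. Stahl, Best uniform rational approximation of $x^\alpha$ on $[0,1]$, *Acta Math.* 190 (2003).

[Tr] L. N. Trefethen, Rational Chebyshev approximation on the unit disk, *Numer. Math.* 37 (1981).

[TNW] L. N. Trefethen, Y. Nakatsukasa, J. A. C. Weideman, Exponential node clustering at singularities for rational approximation, quadrature, and PDEs, *Numer. Math.* 147 (2021).

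[Wi] H. Widom, Hankel matrices, *Trans. Amer. Math. Soc.* 121 (1966).

[XY] S. Xiang, S. Yang, The root-exponential convergence of lightning plus polynomial approximation on corner domains, arXiv:2401.03659.

[XXYZ] S. Xiang, J. Xiang, S. Yang, Y. Zhong, Lightning plus polynomial approximation: optimal root-exponential convergence for singular functions in corner domains, arXiv:2605.30796.

[XZ] F. Xue, T. Zhang, Shifted tapered-pole approximation on finite sectors: an exact asymptotic and dimension control, arXiv:2610.09256.
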